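\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\ddc}{dd^c}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\dm}{\,d\mathfrak{m}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\Aut}{Aut}

\title{Small angle limits of K\"ahler-Einstein edge metrics and collapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

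\begin{abstract}
Let $(X,D)$ be an asymptotically log Fano manifold, with $D$ smooth and irreducible, such that $-K_X-D$ defines a nontrivial fiber space. We show that K\"ahler-Einstein metrics with small cone angle along $D$ exist if a stability threshold $\delta$ of the base is larger than $1$, and do not exist if $\delta<1$. In the first case we prove that they collapse, as currents, to a twisted K\"ahler-Einstein metric on the base when the angle goes to zero, and we determine their potentials up to an error which vanishes uniformly. Apart from the borderline case $\delta=1$, this solves the existence problem of Cheltsov and Rubinstein and proves their convergence conjecture at the level of currents.
\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the behavior as $\beta\to 0$ of K\"ahler-Einstein edge metrics. These are K\"ahler metrics $\ti{\omega}_\beta$ on a projective manifold $X^m$, with cone angle $2\pi\beta$ along a smooth divisor $D$, which solve
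\begin{equation}\label{kee}
\Ric(\ti{\omega}_\beta)=\ti{\omega}_\beta+(1-\beta)[D].
\end{equation}
Their basic theory was developed in \cite{Be,Do,GP,JMR}. When $D$ is anticanonical they exist for all small $\beta$ \cite{Be,JMR}, and Biquard-Guenancia \cite{BG} showed that they collapse to an interval, while a rescaling converges to the Tian-Yau metric. When $-K_X-D$ is big, Fujita \cite{Fu} showed that they do not exist for small $\beta$.

Between these extremes $-K_X-D$ defines a fiber space, and $D$ is fibered by Calabi-Yau manifolds, some of which usually degenerate. As far as we know, this case has so far been studied only on surfaces and in special examples \cite{CR,CRZ,FLSZZ,RZ}. Here we treat it in all dimensions, with no assumption on the singular fibers. Our starting point is the idea of Gross-Tosatti-Zhang \cite{GTZ} that the volume form which a Calabi-Yau fibration induces on its base can be handled as a conical one, since the two differ by a logarithmic factor with a sign on its curvature.

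\subsection{The asymptotically log Fano setting}
Throughout, $D\subset X$ is smooth and irreducible, and $-K_X-(1-\beta)D$ is ample for all $0<\beta\leq\beta_0$. By the basepoint-free theorem there are a fiber space $f:X\to Y^n$ onto a normal projective variety and an ample line bundle $L$ on $Y$ with
$$-K_X-D=f^*L.$$
We assume that $0<n<m$, and we put $k=m-n$. The following was proposed by Cheltsov-Rubinstein \cite[Conjecture 1.11]{CR}.

\begin{conjecture}\label{con}
In this setting:
\begin{itemize}
\item[(a)] Equation \eqref{kee} has a solution for all small $\beta>0$.
\item[(b)] As $\beta\to0$ the solutions converge, in a suitable sense, to a generalized K\"ahler-Einstein metric, which is Calabi-Yau along the general fibers.
\end{itemize}
\end{conjecture}

Part (a) was confirmed for many surfaces in \cite{CR,CRZ}, but Fujita-Liu-S\"u\ss-Zhang-Zhuang \cite{FLSZZ} found counterexamples, and their work suggests that the stability of the base should play a role. The problem is thus to decide when (a) holds. Part (b) was checked in \cite{RZ} for the analogous explicit metrics on Hirzebruch surfaces.

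A general fiber of $f$ is a Fano $k$-fold, on which $D$ cuts out an anticanonical divisor. Let $D\overset{g}{\to}Z\to Y$ be the Stein factorization of $f|_D$, and write $L$ also for its pullback to $Z$, so that $K_D=-g^*L$. If $k\geq2$ then $Z=Y$ and $g$ has Calabi-Yau general fibers. If $k=1$ then $Z$ is a double cover of $Y$, and is the anticanonical model of $D$. For a prime divisor $G$ over $Z$ we set
$$A(G)=\inf_F\frac{A_D(F)}{r_F},\qquad S(G)=\frac{1}{L^n}\int_0^\infty\vol(L-\xi G)\,d\xi,$$
where $A_D$ is the log discrepancy on $D$, and $F$ ranges over the prime divisors over $D$ such that $\ord_F$ restricts to $r_F\ord_G$ on $\mathbb{C}(Z)$, with $r_F>0$. We then define
$$\delta=\inf_G\frac{A(G)}{S(G)}.$$
This is the stability threshold \cite{FO,BJ} of the generalized pair given on $Z$ by the canonical bundle formula. For $k=1$ it is the usual threshold of the Fano variety $Z$. Our first result is:

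\begin{theorem}\label{prin1}
If $\delta>1$, then \eqref{kee} has a unique solution for all sufficiently small $\beta>0$. If $\delta<1$, then it has no solution for any sufficiently small $\beta>0$.
\end{theorem}

The closest earlier statement that we know is Hattori's criterion \cite{Ha} for the adiabatic K-stability of a fixed klt pair with a Calabi-Yau fibration over a curve. In our problem the pair varies with $\beta$ and is no longer klt in the limit, and the base has any dimension.

\subsection{The small angle limit}
We normalize $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\overline{\partial}$. Fix a K\"ahler form $\omega_Y\in c_1(L)$, denote by $\omega_Z$ and $\theta$ its pullbacks to $Z$ and $X$, and choose a smooth form $\chi\in c_1(D)$ with $\theta+\beta_0\chi>0$. The forms
$$\omega_t=\theta+t\chi,\qquad 0<t\leq\beta_0,$$
are K\"ahler, and solutions of \eqref{kee} can be written as $\ti{\omega}_\beta=\omega_\beta+\ddc\vp_\beta$. Let $\ell=\log|s|^2\leq-1$, where $s$ defines $D$ and the Hermitian metric has curvature $\chi$. Lastly, let $U_*$ be the convex function on $[0,\infty)$ with
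\begin{equation}\label{ode}
k(U_*')^{k-1}U_*''=e^{-U_*},\qquad U_*'(0)=0,\qquad U_*'(\infty)=1.
\end{equation}
This is the Calabi ansatz profile which appears in \cite{BG}. The function $u_*(x)=U_*(x)-x$ extends continuously to $[0,\infty]$. Our main result is the following.

\begin{theorem}\label{prin2}
Suppose that $\delta>1$. There is a continuous $\omega_Y$-psh function $\psi$ on $Y$ such that $\omega=\omega_Y+\ddc\psi$, viewed on $Z$, is a K\"ahler metric on a Zariski open set, where it satisfies
\begin{equation}\label{twisted}
\Ric(\omega)=\omega+\omega_{\rm WP}.
\end{equation}
Here $\omega_{\rm WP}$ is the Weil-Petersson form of $g$, which is zero if $k=1$. With the normalization \eqref{ma} below, we have
\begin{equation}\label{goal}
\lim_{\beta\to0}\ \sup_X\big|\vp_\beta-\psi\circ f-u_*(-\beta\ell)\big|=0.
\end{equation}
\end{theorem}

Equation \eqref{twisted} is the generalized K\"ahler-Einstein equation of Song-Tian \cite{ST}, with the positive sign that does not occur in \cite{GTZ}.

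\begin{corollary}\label{cor}
If $\delta>1$, then $\ti{\omega}_\beta\to f^*\omega$ as currents on $X$, with locally uniform convergence of potentials on $X\backslash D$. The image of the normalized volume of $\ti{\omega}_\beta$ under $(f,-\beta\ell):X\backslash D\to Y\times[0,\infty)$ converges weakly to $(L^n)^{-1}\omega^n\otimes e^{-U_*}dx$.
\end{corollary}

For example, let $X=\mathbb{P}^1\times\mathbb{P}^k$ with $k\geq2$, and let $D$ be a general divisor of bidegree $(1,k+1)$. The singular fibers of $g$ are nodal and $\delta=2$, so our results apply. They also apply to a general divisor of bidegree $(2,2)$ in $\mathbb{P}^2\times\mathbb{P}^1$, where $k=1$ and the limit is the K\"ahler-Einstein metric on $\mathbb{P}^2$ with cone angle $\pi$ along a quartic.

Two questions are left open. First, we say nothing about the case $\delta=1$. This includes all surfaces, since then $Z=\mathbb{P}^1$, and there the answer is not determined by $Z$ \cite{CRZ,FLSZZ}. Second, \eqref{goal} suggests that the Gromov-Hausdorff limit is fibered in intervals over $Y$, and that Tian-Yau metrics appear after rescaling the fibers. We do not prove either statement.

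\subsection{Strategy of proof}
As $\beta\to0$, the measure in the Monge-Amp\`ere equation for $\vp_\beta$ concentrates on $D$, and it spreads out along the real variable $x=-\beta\ell$. Its image in $Z$ is a Calabi-Yau fiber integral. In section \ref{sectvol} we use the estimate of \cite{GTZ} to compare this fiber integral with the volume form of a log Fano pair. When $\delta>1$ this gives a Moser-Trudinger inequality on $Z$, and hence the metric $\omega$.

The main task is to lift this inequality to $X$, with constants independent of $\beta$ and sharp in the limit. In section \ref{sectres} we bound the energy of a potential on $X$ by an average of energies on $D$. This is an analytic counterpart of the method of Abban-Zhuang \cite{AZ}, in the spirit of Witt Nystr\"om's work \cite{WN}. In section \ref{sectlim} we pass to the limit in this bound and in the exponential integrals, for potentials of bounded energy. In section \ref{sectex} we remove the energy bound by convexity along geodesics, as is done in proofs of the openness of coercivity (see e.g.\ \cite{PTT}), and we prove Theorem \ref{prin1}. Finally, in section \ref{sectmain} we show that the limiting problem splits into the one on $Z$ and a sharp inequality on the half-line, whose equality case gives Theorem \ref{prin2}.

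\section{The volume form on the base}\label{sectvol}
In this section we set up the variational problem and construct the metric $\omega$. We refer to \cite{GZ,BBEGZ} for standard pluripotential theory.

\subsection{Notation}
Let $V_t=\int_X\omega_t^m$. Since $\theta^{n+1}=0$ and $D$ is $f$-ample, we have
\begin{equation}\label{vt}
V_t=\binom{m}{n}t^k\int_X\theta^n\wedge\chi^k+O(t^{k+1}),\qquad V_t'=m\int_D\omega_t^{m-1},
\end{equation}
with positive leading coefficient. For an $\omega_t$-psh function $\vp$ we write
$$\MA_t(\vp)=\frac{(\omega_t+\ddc\vp)^m}{V_t},\qquad E_t(\vp)=\int_0^1\!\!\int_X\vp\,\MA_t(\tau\vp)\,d\tau,$$
and $\|\vp\|=\sup\vp-E_t(\vp)$. The energy $E_t$ is increasing and concave. We denote by $E^D_t$ the energy of $(D,\omega_t|_D)$, and by $\MA,E$ the corresponding objects on $(Z,\omega_Z)$, all normalized by the volume.

The measures $\MA_t(0)$ have uniformly bounded densities, so $\int_X\vp\MA_t(0)\geq-C$ when $\sup\vp=0$. The functional $J(\vp)=\int_X\vp\MA_t(0)-E_t(\vp)$ satisfies Ding's inequality $J(\tau\vp)\leq\tau^{1+1/m}J(\vp)$ for $0\leq\tau\leq1$ \cite{Di}. Therefore
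\begin{equation}\label{ding}
-\lambda E_t(\vp/\lambda)\leq\lambda^{-1/m}\|\vp\|+C\qquad\text{if }\sup\vp=0,\ \lambda>1,
\end{equation}
with $C$ independent of $t$. The same holds on $Z$, with $n$ in place of $m$.

Let $\mu$ be a smooth volume form on $X$ with $\Ric(\mu)=\theta+\chi$. For $R\geq0$ let $\mu^R$ be the restriction of $e^{-\ell}\mu$ to the shell $\Sigma_R=\{-R-1\leq\ell\leq-R\}$. As $R\to\infty$ these measures converge to the residue $\mu_D$ of $e^{-\ell}\mu$, which is a smooth volume form on $D$ with $\Ric(\mu_D)=\theta|_D$. We scale $\mu$ so that $\mu_D$ has mass $1$, and define
$$\nu=g_*\mu_D,\qquad \mu_\beta=\beta e^{-(1-\beta)\ell}\mu.$$
Since $e^{-\ell}\mu=\int_0^\infty\mu^R\,dR$, for every function $H\geq0$ we have
\begin{equation}\label{slice}
\int_XH\,d\mu_\beta=e^{O(\beta)}\int_0^\infty e^{-x}\left(\int_XH\,d\mu^{x/\beta}\right)dx.
\end{equation}
In particular $\mu_\beta(X)\to1$. Equation \eqref{kee} is equivalent to
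\begin{equation}\label{ma}
\MA_\beta(\vp_\beta)=e^{-\vp_\beta}\mu_\beta.
\end{equation}
The Ding functionals on $X$ and $Z$ are
$$\cD_\beta(\vp)=-E_\beta(\vp)-\log\int_Xe^{-\vp}d\mu_\beta,\qquad \cD_Z(v)=-E(v)-\log\int_Ze^{-v}d\nu.$$

We will use the following known facts.
\begin{itemize}
\item[(P1)] Since $f$ and $g$ have connected fibers, $\theta$-psh functions on $X$ are pulled back from $Y$, and $\theta|_D$-psh functions on $D$ are pulled back from $Z$.
\item[(P2)] Every $\omega_Z$-psh function is a decreasing limit of smooth functions $w$ with $\omega_Z+\ddc w$ K\"ahler, and likewise on $Y$ \cite{CGZ}.
\item[(P3)] A quasi-psh function on a projective manifold has vanishing Lelong numbers if and only if its pullback by a surjective morphism from another projective manifold does \cite{Fa}. Hence, for a function on $Y$ or $Z$, this property can be tested on any projective manifold which surjects onto it. It holds for functions of finite energy \cite{BBEGZ}.
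\item[(P4)] If psh functions $h_j$ converge in $L^1_{\rm loc}$ to a function $h$ with vanishing Lelong numbers, then $e^{-\lambda h_j}\to e^{-\lambda h}$ in $L^1_{\rm loc}$ for all $\lambda>0$ \cite[Theorem 0.2]{DK}.
\end{itemize}

\subsection{The twisted K\"ahler-Einstein metric}
The next statement collects what is known about $\nu$.

\begin{theorem}\label{volest}
There are a resolution $\pi:\ti{Z}\to Z$ and a simple normal crossings divisor $\sum E_i$ on $\ti{Z}$, with defining sections $\sigma_i$ of norm at most $1$, such that the following hold for $b_i=1-A(E_i)<1$ and $B=\sum b_iE_i$.
\begin{itemize}
\item[(a)] For every $G$, the number $A(G)$ is the log discrepancy of $(\ti{Z},B)$ along $G$.
\item[(b)] The $\mathbb{Q}$-divisor $M=-\pi^*L-K_{\ti{Z}}-B$ is semiample.
\item[(c)] We have $\pi^*\nu=\Theta\prod_i|\sigma_i|^{-2b_i}dV$, where $dV$ is a smooth volume form, $\Theta$ is smooth away from $\sum E_i$, the function $-\log\Theta$ is quasi-psh, and
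\begin{equation}\label{logs}
C^{-1}\leq\Theta\leq C\Big(1-\sum_i\log|\sigma_i|\Big)^d.
\end{equation}
\end{itemize}
\end{theorem}
\begin{proof}
For $k=1$ we take a log resolution of $Z$ which dominates $D$. Then $M\sim0$ and $\Theta$ is smooth and positive.

For $k\geq2$, on every sufficiently high model (a) is due to Ambro \cite{Am}, and (b) is the b-semiampleness theorem of Bakker-Filipazzi-Mauri-Tsimerman \cite{BFMT}. Estimate \eqref{logs}, with some exponents $b_i<1$, is \cite[Theorems 2.1 and 2.3]{GTZ}; see also \cite{Ki}. It is stated in \cite{GTZ} for Calabi-Yau total spaces, but its proof is local on the base, and $K_D$ is trivial over small open subsets of $Z$. To identify the exponents, consider the supremum of those $c$ for which $|\sigma_i|^{-2c}$ is $\pi^*\nu$-integrable near a general point of $E_i$. It equals $1-b_i$ by \eqref{logs}, and it equals $A(E_i)$ by a change of variables on a log resolution of $D$.

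Lastly, where $g$ is a submersion we have
\begin{equation}\label{ricnu}
\Ric(\nu)=\omega_Z+\omega_{\rm WP},\qquad\omega_{\rm WP}\geq0.
\end{equation}
So $\ddc(-\log\Theta)$ is bounded below by a smooth form away from $\sum E_i$. As observed in \cite[\S\S4--5]{GTZ}, the lower bound in \eqref{logs} then shows that $-\log\Theta$ extends to a quasi-psh function.
\end{proof}

\begin{proposition}\label{mt}
If $\delta>1$, there are $1<\lambda<2$ and $C>0$ such that
\begin{equation}\label{mtz}
\int_Ze^{-\lambda v}d\nu\leq Ce^{-\lambda E(v)}
\end{equation}
for all $\omega_Z$-psh functions $v$ of finite energy.
\end{proposition}
\begin{proof}
Take $r$ large and divisible, and a general $M_1\in|rM|$. The pair $(\ti{Z},B+M_1)$ has simple normal crossings and coefficients at most $1$, so $\ord_G(M_1)\leq A(G)$ for all $G$. The log discrepancies of $(\ti{Z},B+M_1/r)$ are therefore at least $(1-1/r)A(G)$.

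Let $\Delta=\pi_*(B+M_1/r)$. It is effective, because $A(G)\leq1$ for prime divisors $G\subset Z$. Also $K_Z+\Delta\sim_{\mathbb{Q}}-L$, and $\pi$ is crepant. Thus $(Z,\Delta)$ is a klt log Fano pair with stability threshold at least $(1-1/r)\delta>1$, which means that it is uniformly K-stable \cite{FO,BJ}. By Li-Tian-Wang \cite{LTW} (see also \cite{Li2}) its Mabuchi functional is coercive. By \cite[Proposition 4.11]{BBEGZ}, this is equivalent to \eqref{mtz} for the adapted measure $\mu_\Delta$ of the pair, with some exponent $\lambda'>1$.

The measure $\pi^*\mu_\Delta$ has the poles prescribed by $B+M_1/r$. So \eqref{logs} gives $\pi^*\nu\leq C(1-\sum\log|\sigma_i|)^d\pi^*\mu_\Delta$, and the logarithmic factor lies in $L^p(\pi^*\mu_\Delta)$ for every $p$. H\"older's inequality now gives \eqref{mtz} for all $\lambda<\lambda'$.
\end{proof}

\begin{proposition}\label{base}
If $\delta>1$, then $\cD_Z$ has a unique minimizer $\psi$ with $\int_Ze^{-\psi}d\nu=1$. It is the pullback of a continuous function on $Y$, it solves $\MA(\psi)=e^{-\psi}\nu$, and on a Zariski open set $\omega_Z+\ddc\psi$ is a K\"ahler metric which satisfies \eqref{twisted}.
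\end{proposition}
\begin{proof}
By \eqref{mtz} and \eqref{ding} we have $\cD_Z(v)\geq c\|v\|-C$ with $c>0$. The measure $\pi^*\nu$ has density in $L^p$ for some $p>1$. The variational method of \cite{BBEGZ} therefore shows that minimizers exist and solve the stated equation. They form a set of bounded energy, on which $e^{-\psi}$ is bounded in every $L^p$, so they are uniformly bounded and continuous \cite{EGZ,CGZ}. By Theorem \ref{volest}(c), the density of $e^{-\psi}\nu$ on $\ti{Z}$ has the form $e^{\psi^+-\psi^-}$ with $\psi^\pm$ quasi-psh and $e^{-\psi^-}\in L^p$. The Laplacian estimate \cite[Theorem B.1]{BBEGZ} and elliptic regularity show that $\psi$ is smooth on a Zariski open set, and \eqref{twisted} follows from \eqref{ricnu}.

For uniqueness, suppose first that $H^1(D,\mathcal{O}_D)=0$. Join two minimizers by a bounded geodesic $\psi_\tau$, along which $E$ is affine, and view $g^*\psi_\tau$ as semipositive metrics on $-K_D$. By Berndtsson \cite[Theorem 1.1]{Bn}, the function $-\log\int_De^{-g^*\psi_\tau}d\mu_D$ is convex, and so it is affine. By \cite[Theorem 1.2]{Bn}, which requires $-K_D\geq0$ and $H^1(D,\mathcal{O}_D)=0$, the currents $g^*(\omega_Z+\ddc\psi_\tau)$ for $0<\tau<1$ then lie in one orbit of $\Aut^0(D)$. It suffices to show that this group acts trivially on $Z$.

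Its natural action on metrics on $-K_D$ preserves the integral term of $\cD_Z$, and changes $E$ by an additive character. This character vanishes since $\cD_Z$ is bounded below, so the group permutes the minimizers. Embed $Z$ equivariantly by a complete linear system $|NL|$. As the minimizers are uniformly bounded, the functions $\log(|\gamma z|/|z|)$ on $Z$ have bounded oscillation, uniformly in $\gamma\in\Aut^0(D)$. Any limit of the matrices $\gamma/\|\gamma\|$ thus defines a finite morphism $Z\to Z$. This is surjective, so the limit matrix is invertible. The image of $\Aut^0(D)$ in the projective linear group is then compact, connected and algebraic, hence trivial.

Suppose now that $H^1(D,\mathcal{O}_D)\neq0$. Since $H^1(X,\mathcal{O}_X)=0$ and $-D=K_X+f^*L$, Koll\'ar's vanishing theorem \cite{Ko} gives
$$0\neq H^2(X,K_X+f^*L)=H^0(Y,R^2f_*K_X\otimes L).$$
The sheaf $R^2f_*K_X$ is torsion-free \cite{Ko} and the general fiber of $f$ is Fano, so $k=2$ and $Z=Y$. Then $R^2f_*K_X=K_Z$ on the smooth locus \cite[Proposition 7.6]{Ko}, and $K_Z+L$ is effective. On the other hand $K_Z+L\sim_{\mathbb{Q}}-\pi_*B-\pi_*M_1/r$, so $\pi_*B=\pi_*M_1=0$ and $Z$ is a klt Fano variety with $-K_Z\sim_{\mathbb{Q}}L$. Let $\mu_Z$ be its adapted measure. By \eqref{ricnu} and \eqref{logs}, the function $-\log(\nu/\mu_Z)$ is psh outside a set of codimension $2$, and so it is constant. Uniqueness now follows from coercivity by \cite[Theorem 5.4]{BBEGZ}.

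Finally, if $k=1$ the involution of $Z$ over $Y$ preserves $\omega_Z$, and hence also $\nu$, which is the adapted measure of $Z$. By uniqueness it preserves $\psi$, which thus descends to $Y$.
\end{proof}

\section{Restricting the energy to the divisor}\label{sectres}
In this section $\beta$ is fixed and $\vp$ is a continuous $\omega_\beta$-psh function. For $0<t\leq\beta$ we define
\begin{equation}\label{env}
v_t=\sup\{v\ \ \omega_t\text{-psh}\ :\ v+(\beta-t)\ell\leq\vp\}.
\end{equation}
Then $v_t$ is $\omega_t$-psh, it satisfies the constraint in \eqref{env}, and $v_\beta=\vp$. The constraint bounds $v_t$ above on a fixed open set away from $D$, so
\begin{equation}\label{bdd}
\inf\vp\leq v_t\leq\sup\vp+C,
\end{equation}
with $C$ independent of $\vp,\beta,t$. Convex combinations of competitors are competitors, so $t\mapsto v_t$ is concave at each point. For $t<\beta$, the function $v_t$ is the envelope of the continuous function $\min(\vp-(\beta-t)\ell,C')$ for any large $C'$. Hence $\MA_t(v_t)$ is carried by the set where $v_t+(\beta-t)\ell=\vp$.

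\begin{proposition}\label{az}
We have
\begin{equation}\label{azeq}
E_\beta(\vp)\leq\frac{1}{V_\beta}\int_0^\beta E^D_t(v_t|_D)\,V_t'\,dt.
\end{equation}
\end{proposition}
\begin{proof}
Write $\cE_t=V_tE_t$. Fix $t_0>0$, and choose $K$ with $\chi+K\omega_t\geq0$ for all $t\in[t_0,\beta]$. Let $t_0\leq t<t+\ve\leq\beta$ with $\ve$ small. The error terms below may depend on $\vp,\beta,t_0$, but not on $t$. Put
$$v=v_t,\qquad w=(1-K\ve)v,\qquad\rho=(\omega_t+\ddc v)^m.$$
Then
$$\omega_{t+\ve}+\ddc w=(1-K\ve)(\omega_t+\ddc v)+\ve(\chi+K\omega_t)\geq0,$$
and so $(\omega_{t+\ve}+\ddc w)^m=(1-K\ve)^m\rho+\rho'$, where $\rho'\geq0$ has mass $O(\ve)$.

By \eqref{bdd} and concavity in $t$, we have $v_{t+\ve}-w\leq O(\ve)$ on $X$. On the set which carries $\rho$, the constraint for $v_{t+\ve}$ gives the better bound $v_{t+\ve}-v\leq\ve\ell$. Also $\int_X|\ell|\,d\rho$ is bounded, by the Chern-Levine-Nirenberg inequality. Concavity of the energy therefore gives
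\begin{equation}\label{a1}
\begin{split}
\cE_{t+\ve}(v_{t+\ve})&\leq\cE_{t+\ve}(w)+\int_X(v_{t+\ve}-w)(\omega_{t+\ve}+\ddc w)^m\\
&\leq\cE_{t+\ve}(w)+\ve\int_X(\ell+Kv)\,d\rho+O(\ve^2).
\end{split}
\end{equation}
Next, $\cE_{t+\ve}(w)$ is a polynomial in $\ve$ with bounded coefficients, and
\begin{equation}\label{a2}
\cE_{t+\ve}(w)=\cE_t(v)-K\ve\int_Xv\,d\rho+\ve I+O(\ve^2),
\end{equation}
where
$$I=m\int_0^1\!\!\int_Xv\,\chi\wedge(\omega_t+\tau\ddc v)^{m-1}d\tau.$$
We substitute $\chi=[D]-\ddc\ell$ and integrate by parts, which is allowed since $v$ is bounded. Using \eqref{vt}, we obtain
$$I=V_t'\,E^D_t(v|_D)-\int_X\ell\,d\rho+\int_X\ell\,\omega_t^m.$$
The last term is negative. Combining this with \eqref{a1} and \eqref{a2} gives
$$\cE_{t+\ve}(v_{t+\ve})-\cE_t(v_t)\leq\ve V'_t\,E_t^D(v_t|_D)+O(\ve^2).$$
The family $v_t$ is locally Lipschitz in $t\in(0,\beta)$ for the supremum norm, so $E_t^D(v_t|_D)$ is a bounded continuous function of $t$. Summing over finer and finer partitions of $[t_0,\beta]$, we get
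$$\cE_\beta(\vp)-\cE_{t_0}(v_{t_0})\leq\int_{t_0}^\beta E_t^D(v_t|_D)V_t'\,dt.$$
Finally, $\cE_{t_0}(v_{t_0})\to0$ as $t_0\to0$, by \eqref{bdd} and since $V_{t_0}\to0$.
\end{proof}

\section{Estimates in the collapsing limit}\label{sectlim}
We now study both terms of $\cD_\beta$ along sequences with $\beta\to0$. In the next two lemmas $t_j\to0$, and the $v_j$ are bounded $\omega_{t_j}$-psh functions on $X$, uniformly bounded above, whose restrictions to $D$ converge in $L^1(D)$. By (P1) the limit is $g^*v$ for an $\omega_Z$-psh function $v$.

\begin{lemma}\label{usc}
We have $\limsup_jE^D_{t_j}(v_j|_D)\leq E(v)$.
\end{lemma}
\begin{proof}
Let $w\geq v$ be smooth with $\omega_Z+\ddc w$ K\"ahler. This form dominates $c\,\omega_Z$ for some $c>0$, so $g^*w$ is $\omega_t|_D$-psh for small $t$. By Hartogs' lemma $v_j|_D\leq g^*w+o(1)$, and hence $E^D_{t_j}(v_j|_D)\leq E^D_{t_j}(g^*w)+o(1)$. Now
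$$\big(g^*(\omega_Z+\tau\ddc w)+t\chi\big)^{m-1}=\binom{m-1}{n}t^{k-1}g^*(\omega_Z+\tau\ddc w)^n\wedge\chi^{k-1}+O(t^k),$$
and $\chi^{k-1}$ has the same integral on all general fibers of $g$. Thus $E^D_t(g^*w)\to E(w)$ as $t\to0$. We conclude by letting $w$ decrease to $v$, using (P2).
\end{proof}

\begin{lemma}\label{shell}
Suppose that $E(v)>-\infty$, and let $\lambda>0$.
\begin{itemize}
\item[(a)] If $R_j\to\infty$, then $\limsup_j\int_Xe^{-\lambda v_j}d\mu^{R_j}\leq\int_Ze^{-\lambda v}d\nu$.
\item[(b)] If $R_j\to\infty$ and $v$ comes from a continuous function on $Y$, then $\int_X(e^{-v_j}-e^{-v\circ f})_+\,d\mu^{R_j}\to0$.
\item[(c)] The integrals $\int_Xe^{-\lambda v_j}d\mu^R$ are bounded independently of $j$ and $R\geq0$.
\end{itemize}
\end{lemma}
\begin{proof}
It is enough to argue along subsequences. Cover $D$ by finitely many charts with coordinates $(z,\zeta)\in\mathbb{C}\times W$ in which $D=\{z=0\}$, and fix a subordinate partition of unity. In each chart we substitute $z=e^{-R_j/2}z'$ and set
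$$h_j(z',\zeta)=v_j(e^{-R_j/2}z',\zeta).$$
In the coordinates $(z',\zeta)$, local potentials of $\omega_{t_j}$ converge locally uniformly to a potential of $\theta|_D$, which depends only on $\zeta$. The $h_j$ are bounded above, and they do not diverge to $-\infty$ because $h_j(0,\cdot)\to g^*v$. So a subsequence converges in $L^1_{\rm loc}(\mathbb{C}\times W)$ to a quasi-psh function $h$.

This limit is subharmonic in $z'\in\mathbb{C}$ and bounded above, so it depends only on $\zeta$. Since $\limsup_j h_j(0,\zeta)\leq h(0,\zeta)$, we have $h\geq g^*v$. By (P3), $h$ has vanishing Lelong numbers, and (P4) gives
$$e^{-\lambda h_j}\to e^{-\lambda h}\leq e^{-\lambda g^*v}\quad\text{in }L^1_{\rm loc}.$$
In the new coordinates the measures $\mu^{R_j}$ are supported in a fixed annulus in $z'$, and their densities converge boundedly almost everywhere. The limit measure projects to $\mu_D$. This proves (a) and (b).

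If (c) failed, the integrals would be unbounded along some sequence $R_j$ with $j\to\infty$, and by (a) we may assume that $R_j$ is bounded. Pass to a subsequence with $v_j\to v_\infty$ in $L^1(X)$. Then $v_\infty$ is $\theta$-psh, so it comes from $Y$, and $v_\infty|_D\geq g^*v$. Since $D$ surjects onto $Y$, (P3) shows that $v_\infty$ has vanishing Lelong numbers on all of $X$. By (P4) the integrals $\int_Xe^{-\lambda v_j}d\mu$ are bounded, which is a contradiction.
\end{proof}

Let $\mathfrak{m}$ be the probability measure $kq^{k-1}dq$ on $(0,1)$. The main result of this section is the following.

\begin{proposition}\label{cpt}
Let $\beta_j\to0$, and let $\vp_j$ be continuous $\omega_{\beta_j}$-psh functions with $\sup\vp_j=0$ and $\|\vp_j\|$ bounded. Denote by $v_{j,q}$ the envelope \eqref{env} of $\vp_j$ at $t=q\beta_j$. After passing to a subsequence, for each $0<q<1$ we have $v_{j,q}|_D\to g^*\psi_q$ in $L^1(D)$. The functions $\psi_q$ have finite energy, are uniformly bounded above and are concave in $q$. Moreover,
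\begin{equation}\label{lim1}
\limsup_jE_{\beta_j}(\vp_j)\leq\int_0^1E(\psi_q)\dm,
\end{equation}
and for every $\lambda>0$,
\begin{equation}\label{lim2}
\limsup_j\int_Xe^{-\lambda\vp_j}d\mu_{\beta_j}\leq\int_0^\infty e^{-x}\inf_{0<q<1}\left(e^{\lambda(1-q)x}\int_Ze^{-\lambda\psi_q}d\nu\right)dx.
\end{equation}
\end{proposition}
\begin{proof}
Let $e_j(q)=E^D_{q\beta_j}(v_{j,q}|_D)$. By \eqref{vt}, inequality \eqref{azeq} takes the form
\begin{equation}\label{azj}
E_{\beta_j}(\vp_j)\leq\int_0^1e_j(q)\,d\mathfrak{m}_j,
\end{equation}
where the $\mathfrak{m}_j$ are probability measures whose densities converge uniformly to that of $\mathfrak{m}$.

By \eqref{bdd}, the functions $F_j(q)=C-v_{j,q}|_D$ are nonnegative, and they are convex in $q$. We also have
$$e_j(q)\leq\sup_Dv_{j,q}\leq C'-\int_DF_j(q)\,d\mu_D.$$
So by \eqref{azj} the convex functions $q\mapsto\int_DF_j(q)\,d\mu_D$ have bounded integrals against $\mathfrak{m}_j$, and they are therefore locally uniformly bounded on $(0,1)$. For $q,q'\in[2\eta,1-2\eta]$, convexity gives
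$$|F_j(q)-F_j(q')|\leq\eta^{-1}|q-q'|\,\big(F_j(\eta)+F_j(1-\eta)\big).$$
Thus $q\mapsto v_{j,q}|_D\in L^1(D)$ is locally equicontinuous. By compactness of quasi-psh functions and Arzel\`a-Ascoli, a subsequence converges for all $q$. The limits $\psi_q$ inherit the upper bound and the concavity.

Now \eqref{lim1} follows from \eqref{azj}, Lemma \ref{usc} and Fatou's lemma. In particular $E(\psi_q)$ is finite for almost every $q$, and so for all $q$, since it is concave in $q$.

On the shell $\Sigma_{x/\beta_j}$, the constraint in \eqref{env} gives
\begin{equation}\label{low}
\vp_j\geq v_{j,q}-(1-q)(x+\beta_j).
\end{equation}
By Lemma \ref{shell}(a), for every $x>0$ and every $q$ we obtain
$$\limsup_j\int_Xe^{-\lambda\vp_j}d\mu^{x/\beta_j}\leq e^{\lambda(1-q)x}\int_Ze^{-\lambda\psi_q}d\nu.$$
Fix $q_0$ with $\lambda(1-q_0)<1$. By \eqref{low} and Lemma \ref{shell}(c),
\begin{equation}\label{dom}
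\int_Xe^{-\lambda\vp_j}d\mu^{x/\beta_j}\leq Ce^{\lambda(1-q_0)x}
\end{equation}
for all $j$ and $x$. We can therefore apply Fatou's lemma in \eqref{slice}, and \eqref{lim2} follows.
\end{proof}

\section{Existence for small angles}\label{sectex}
In this section we prove Theorem \ref{prin1}. The existence statement comes from the following uniform estimate.

\begin{theorem}\label{coer}
Suppose that $\delta>1$, and let $\lambda$ be as in Proposition \ref{mt}. There are $c,C>0$ such that for all small $\beta$ and all $\omega_\beta$-psh functions $\vp$ of finite energy,
\begin{equation}\label{coereq}
\cD_\beta(\vp)\geq c\|\vp\|-C.
\end{equation}
Furthermore, there is a constant $C_0$ with the following property. For every $\Lambda>0$, if $\beta$ is small in terms of $\Lambda$ and $\vp$ is continuous with $\|\vp\|\leq\Lambda$, then
\begin{equation}\label{mtx}
\log\int_Xe^{-\lambda\vp}d\mu_\beta+\lambda E_\beta(\vp)\leq C_0.
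\end{equation}
\end{theorem}
\begin{proof}
We start with \eqref{mtx}. Take any sequence as in Proposition \ref{cpt}, and let $\bar q=k/(k+1)$ be the barycenter of $\mathfrak{m}$. By \eqref{lim1} and Jensen's inequality, $\limsup_jE_{\beta_j}(\vp_j)\leq E(\psi_{\bar q})$. Taking $q=\bar q$ in \eqref{lim2} and using \eqref{mtz}, we get
$$\limsup_j\int_Xe^{-\lambda\vp_j}d\mu_{\beta_j}\leq Ce^{-\lambda E(\psi_{\bar q})}\int_0^\infty e^{-x+\frac{\lambda x}{k+1}}dx,$$
where the integral converges because $\lambda<2\leq k+1$. So the $\limsup$ of the left hand side of \eqref{mtx} is bounded by a constant which does not depend on the sequence. This proves \eqref{mtx}, by contradiction.

Now let $\vp$ be continuous with $\sup\vp=0$ and $\|\vp\|\leq\Lambda$. Then $\|\vp/\lambda\|\leq\Lambda$ as well. Applying \eqref{mtx} to $\vp/\lambda$ and using \eqref{ding}, we find
\begin{equation}\label{ball}
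\cD_\beta(\vp)\geq2c\|\vp\|-C_1,\qquad 2c=1-\lambda^{-1/m},
\end{equation}
where $C_1$ does not depend on $\Lambda$. We fix $\Lambda$ with $c\Lambda\geq C_1+1$, and take $\beta$ so small that \eqref{ball} holds and $|\cD_\beta(0)|\leq1$.

Let $\vp$ be a smooth K\"ahler potential with $\sup\vp=0$ and $\|\vp\|>\Lambda$, and let $\vp^\tau$, $0\leq\tau\leq1$, be the continuous geodesic from $0$ to $\vp$. We have $\vp\leq\vp^\tau\leq0$, and $E_\beta$ is affine along the geodesic, so $\|\vp^\tau\|=\tau\|\vp\|$. The function $\cD_\beta(\vp^\tau)$ is convex \cite{Bn,BBEGZ}. Choosing $\tau=\Lambda/\|\vp\|$, we conclude from \eqref{ball} that
$$\cD_\beta(\vp)-\cD_\beta(0)\geq\tau^{-1}\big(\cD_\beta(\vp^\tau)-\cD_\beta(0)\big)\geq\tau^{-1}c\Lambda=c\|\vp\|.$$
Together with \eqref{ball}, this proves \eqref{coereq} for smooth potentials. The general case follows by decreasing approximation.
\end{proof}

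\begin{proof}[Proof of Theorem \ref{prin1}]
If $\delta>1$, then \eqref{coereq} implies that \eqref{ma} has a unique solution, which is continuous and minimizes $\cD_\beta$ \cite{Be,BBEGZ}. It defines a metric with cone angle $2\pi\beta$ by \cite{JMR,GP}.

Suppose that $\delta<1$, and choose $G$ over $Z$ with $A(G)<S(G)$. If $k=1$, Zhuang's theorem \cite{Zh} allows us to take $G$ invariant under the involution of $Z$. In either case $\ord_G$ restricts to $r\ord_{G'}$ for a prime divisor $G'$ over $Y$, and $G$ is the only divisor over $Z$ above $G'$. Hence $S(G)=rS(G')$, and $\alpha=A(G)/r$ satisfies $\alpha<S(G')$.

Let $\ti{Y}$ be a smooth model of $Y$ on which $G'$ is a divisor. Take a resolution $\ti{X}\to X$ with a morphism $\ti{f}:\ti{X}\to\ti{Y}$, such that the proper transform $\ti{D}$, the exceptional divisors and $\ti{f}^*G'$ have simple normal crossings together. The infimum which defines $A(G)$ is attained by a component $F_0$ of $\ti{f}^*G'|_{\ti{D}}$, and $F_0$ lies on a unique component $F$ of $\ti{f}^*G'$. Let $b$ be the multiplicity of $F$ in $\ti{f}^*G'$. By transversality and adjunction, $A_{X,D}(F)=A_D(F_0)=b\alpha$. Therefore
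\begin{equation}\label{disc}
A_{X,(1-\beta)D}(F)=b\alpha+\beta\ord_F(D)\to b\alpha\quad\text{as }\beta\to0.
\end{equation}

Write $f^*L+\beta D=(1-\tau)f^*L+\tau H$, where $\tau=\beta/\beta_0$ and $H=f^*L+\beta_0D$ is ample. If $L-\xi G'$ is big, Fujita approximation gives a nef class $P$ on a higher model with $L-\xi G'-P$ effective and $P^n$ as close as we like to $\vol(L-\xi G')$. Omitting pullbacks, we have
\[\begin{split}
\vol\big(f^*L+\beta D-(1-\tau)b\xi F\big)&\geq\big((1-\tau)P+\tau H\big)^m\\
&\geq\binom{m}{n}(1-\tau)^n\tau^k\,P^n\cdot H^k=\left(\frac{P^n}{L^n}+o(1)\right)V_\beta.
\end{split}\]
By Fatou's lemma,
$$\liminf_{\beta\to0}\frac{1}{V_\beta}\int_0^\infty\vol(f^*L+\beta D-\xi F)\,d\xi\geq bS(G')>b\alpha.$$
Comparing with \eqref{disc}, the valuative criterion \cite{Fu2,Li} shows that $(X,(1-\beta)D)$ is K-unstable for all small $\beta$. By \cite{Be2}, equation \eqref{kee} then has no solution.
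\end{proof}

\section{The small angle limit}\label{sectmain}
In this section we assume that $\delta>1$ and prove Theorem \ref{prin2}, with $\psi$ given by Proposition \ref{base}.

\subsection{An inequality on the half-line}
The solution of \eqref{ode} is given parametrically, for $0\leq q<1$, by
$$x_*(q)=\int_0^q\frac{(k+1)\tau^{k-1}}{1-\tau^{k+1}}\,d\tau,\qquad e^{-U_*(x_*(q))}=\frac{k}{k+1}\big(1-q^{k+1}\big).$$
Indeed, these formulas give $U_*'(x_*(q))=q$, and show that $x_*$ carries $\mathfrak{m}$ to $e^{-U_*}dx$. They also show that $u_*$ is bounded and decreasing. Let
$$a_*(q)=\inf_{x\geq0}\big(U_*(x)-qx\big),\qquad\gamma=\int_0^1a_*\dm.$$
The proof of the next lemma is the transport argument familiar from the Pr\'ekopa-Leindler inequality.

\begin{lemma}\label{line}
Let $a:(0,1)\to\mathbb{R}$ be measurable and bounded above, and let $U(x)=\sup_q(qx+a(q))$. Then
$$\int_0^1a\dm+\log\int_0^\infty e^{-U}dx\leq\gamma.$$
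If equality holds, there is a constant $c$ with $U=U_*+c$ and $a=a_*+c$ almost everywhere.
\end{lemma}
\begin{proof}
After adding a constant to $a$, we may assume that $\int_0^\infty e^{-U}dx=1$. Let $x(q)$ be the increasing map which carries $\mathfrak{m}$ to $e^{-U}dx$. Then $x(0)=0$ and $U(x(q))=\log\big(x'(q)/kq^{k-1}\big)$. By Fubini,
$$\int_0^1q\,x(q)\dm=\int_0^1x'(\tau)\frac{k}{k+1}\big(1-\tau^{k+1}\big)\,d\tau=\int_0^1\frac{x'}{x_*'}\dm.$$
Since $a(q)\leq U(x(q))-qx(q)$, we obtain
$$\int_0^1a\dm\leq\int_0^1\left(\log\frac{x'}{x_*'}-\frac{x'}{x_*'}\right)d\mathfrak{m}+\int_0^1\log\frac{x_*'}{kq^{k-1}}\dm.$$
The first integrand is at most $-1$, with equality only where $x'=x_*'$. For $a=a_*$ all of these inequalities are equalities, which proves the bound. In the case of equality we get $x=x_*$, hence $U=U_*$, and also $a(q)=U(x(q))-qx(q)=a_*(q)$ almost everywhere.
\end{proof}

\subsection{Model potentials}
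Put $W_\beta=\psi\circ f+u_*(-\beta\ell)$. These functions are continuous and uniformly bounded, and $\int_Xe^{-W_\beta}d\mu_\beta\to1$ by \eqref{slice}.

\begin{lemma}\label{model}
Given $\ve>0$, for all small $\beta$ there are smooth $\omega_\beta$-psh functions $w_\beta$ such that
$$|w_\beta-W_\beta|\leq2\ve,\qquad\MA_\beta(w_\beta)\leq C_\ve\mu_\beta,\qquad\liminf_{\beta\to0}E_\beta(w_\beta)\geq E(\psi)+\gamma-2\ve.$$
In particular,
\begin{equation}\label{upper}
\limsup_{\beta\to0}\,\inf\cD_\beta\leq\cD_Z(\psi)-\gamma.
\end{equation}
\end{lemma}
\begin{proof}
By (P2) and Dini's theorem, there is a smooth function $v$ on $Y$ with $|v-\psi|\leq\ve$ and $\omega_v=\omega_Y+\ddc v$ K\"ahler. Choose a smooth convex function $u$ on $[0,\infty)$ with $|u-u_*|\leq\ve$, such that $u'=-1$ near $0$ and $u'=0$ near infinity. Let $Q=1+u'$ and $w_\beta=f^*v+u(-\beta\ell)$. Then
$$\omega_\beta+\ddc w_\beta=\Omega+\beta^2Q'\,d\ell\wedge d^c\ell,\qquad\Omega=f^*\omega_v+\beta Q\chi,$$
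where $Q$ and $Q'$ are evaluated at $-\beta\ell$. This form is semipositive for small $\beta$, and its top power is
\begin{multline}\label{top}
\binom{m}{n}\beta^k\Big(Q^kf^*\omega_v^n\wedge\chi^k+kQ^{k-1}Q'\,\beta\,d\ell\wedge d^c\ell\wedge f^*\omega_v^n\wedge\chi^{k-1}\Big)\\
+O(\beta^{k+1})\big(Q+\beta Q'e^{-\ell}\big)\mu.
\end{multline}
On the support of $Q$ we have $\ell\leq-c/\beta$, so there $\mu\leq C\mu_\beta$. On the support of $Q'$ the function $\beta\ell$ is bounded, so there $\beta e^{-\ell}\mu\leq C\mu_\beta$. By \eqref{vt}, this gives the bound for $\MA_\beta(w_\beta)$.

Formula \eqref{top} also applies to $\tau w_\beta$ for $0\leq\tau\leq1$, with $v$ and $Q$ replaced by $\tau v$ and $Q_\tau=1+\tau u'$. In the variable $x=-\beta\ell$, the form $\beta\,d\ell\wedge d^c\ell$ converges to $dx\otimes[D]$. Hence the image of $\MA_\beta(\tau w_\beta)$ under $(f,-\beta\ell)$ converges to the product of $(L^n)^{-1}\omega_{\tau v}^n$ with the probability measure $Q_\tau(0)^k\delta_0+d(Q_\tau^k)$. The integral of $u$ against the latter is $u(0)+\int_0^\infty u'(1-Q_\tau^k)\,dx$. Integrating in $\tau$, we get
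$$\lim_{\beta\to0}E_\beta(w_\beta)=E(v)+u(0)+\int_0^\infty\left(Q-1+\frac{1-Q^{k+1}}{k+1}\right)dx.$$
On the other hand, the function
$$a(q)=\inf_{x\geq0}\big(u(x)+x-qx\big)=u(0)-\int_0^\infty(q-Q)_+\,dx$$
satisfies $|a-a_*|\leq\ve$, and
$$\int_0^1(q-Q)_+\dm=1-Q-\frac{1-Q^{k+1}}{k+1}.$$
So the limit of the energies is $E(v)+\int_0^1a\dm\geq E(\psi)+\gamma-2\ve$. Finally, $\limsup_\beta\cD_\beta(w_\beta)\leq\cD_Z(\psi)-\gamma+4\ve$, which gives \eqref{upper}.
\end{proof}

\subsection{Convergence of the volume forms}
We first prove a weak version of \eqref{goal}.

\begin{proposition}\label{tv}
As $\beta\to0$, the quantities $\|\vp_\beta\|$ and $\sup\vp_\beta$ remain bounded, and
\begin{equation}\label{tveq}
\int_X\big|e^{-\vp_\beta}-e^{-W_\beta}\big|\,d\mu_\beta\to0.
\end{equation}
\end{proposition}
\begin{proof}
Since $\vp_\beta$ minimizes $\cD_\beta$, the bound for $\|\vp_\beta\|$ follows from \eqref{coereq}. Given $\beta_j\to0$, we apply Proposition \ref{cpt} to $\vp_j=\vp_{\beta_j}-\sup\vp_{\beta_j}$. It suffices to prove the remaining claims along the resulting subsequence. Let
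$$a(q)=-\log\int_Ze^{-\psi_q}d\nu,\qquad U(x)=\sup_q\big(qx+a(q)\big).$$
For $\lambda=1$, the right hand side of \eqref{lim2} equals $\int_0^\infty e^{-U}dx$. Using \eqref{upper}, \eqref{lim1}, \eqref{lim2} and Lemma \ref{line}, we obtain
\[\begin{split}
\cD_Z(\psi)-\gamma&\geq\limsup_j\cD_{\beta_j}(\vp_j)\geq\liminf_j\cD_{\beta_j}(\vp_j)\\
&\geq-\int_0^1E(\psi_q)\dm-\log\int_0^\infty e^{-U}dx\\
&=\int_0^1\cD_Z(\psi_q)\dm-\left(\int_0^1a\dm+\log\int_0^\infty e^{-U}dx\right)\\
&\geq\cD_Z(\psi)-\gamma.
\end{split}\]
So equality holds at every step. By Proposition \ref{base} and Lemma \ref{line}, there is a constant $c$ such that
$$\psi_q=\psi+a_*(q)+c\quad\text{for almost every }q,\qquad\int_Xe^{-\vp_j}d\mu_{\beta_j}\to e^{-c}.$$
By \eqref{ma} we have $\int_Xe^{-\vp_{\beta_j}}d\mu_{\beta_j}=1$, so $\sup\vp_{\beta_j}\to-c$. After translating $\vp_j$ and its envelopes by this convergent sequence, we may assume that $\vp_j=\vp_{\beta_j}$ and $c=0$.

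Fix $x>0$. By \eqref{low} and Lemma \ref{shell}(b), for almost every $q$ we have
$$\limsup_j\int_X\big(e^{-\vp_j}-e^{-\psi\circ f-u_*(x)}\big)_+\,d\mu^{x/\beta_j}\leq e^{(1-q)x-a_*(q)}-e^{-u_*(x)}.$$
The right hand side tends to zero as $q\to U_*'(x)$. On $\Sigma_{x/\beta_j}$ we have $|u_*(-\beta_j\ell)-u_*(x)|\leq\beta_j$. So \eqref{slice}, \eqref{dom} and dominated convergence give
$$\int_X\big(e^{-\vp_j}-e^{-W_{\beta_j}}\big)_+\,d\mu_{\beta_j}\to0.$$
The integrals of $e^{-\vp_j}$ and $e^{-W_{\beta_j}}$ both tend to $1$, and \eqref{tveq} follows.
\end{proof}

\subsection{Uniform convergence}
The last step is the capacity method of Ko\l odziej, in the form given in \cite{EGZ}. We include the argument to show that its constants do not depend on $\beta$. For a Borel set $K$, let $\Capa_\beta(K)$ be the supremum of $\int_K\MA_\beta(h)$ over all $\omega_\beta$-psh functions with $-1\leq h\leq0$.

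\begin{lemma}\label{cap}
For every $N$ we have $\mu_\beta\leq C_N\Capa_\beta^N$, uniformly for small $\beta$.
\end{lemma}
\begin{proof}
Let $v$ be $\omega_\beta$-psh with $\sup v=0$, and for $T>0$ let $v_T=\max(v,-T)$. The energy of $v_T$ is the average of its integrals against $m+1$ probability measures, one of which is $\MA_\beta(0)$. Hence $-E_\beta(v_T)\leq\frac{m}{m+1}T+C$. Since $\cD_\beta(v_T)\geq-C$ by \eqref{coereq}, we get
$$\mu_\beta\{v\leq-T\}\leq e^{-T}\int_Xe^{-v_T}d\mu_\beta\leq Ce^{-T/(m+1)}.$$
We apply this to $V_K^*-T$, where $V_K^*$ is the global extremal function of a nonpluripolar compact set $K$ and $T=\sup V_K^*$. The Alexander-Taylor inequality says that either $\Capa_\beta(K)=1$ or $T\geq\Capa_\beta(K)^{-1/m}$, and the lemma follows.
\end{proof}

\begin{lemma}\label{stab}
Let $\vp,\vp'$ be bounded $\omega_\beta$-psh functions with $|\vp'|\leq\Lambda$ and $\MA_\beta(\vp)\leq C_2\Capa_\beta^2$. Let $F(s)$ be the mass of $\MA_\beta(\vp)$ on $\{\vp'-\vp>s\}$. If $2C_2F(s)\leq1$, then
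$$\sup_X(\vp'-\vp)\leq s+CF(s)^{1/2m},$$
where $C$ depends only on $m,\Lambda,C_2$.
\end{lemma}
\begin{proof}
For $0<\tau\leq1$ and $h$ as in the definition of $\Capa_\beta$, the function $(1-\tau)\vp'+\tau h-\Lambda\tau$ is $\omega_\beta$-psh and lies between $\vp'-(2\Lambda+1)\tau$ and $\vp'$. The comparison principle gives
$$\tau^m\Capa_\beta\{\vp'-\vp>s+(2\Lambda+1)\tau\}\leq F(s),$$
and so $F(s+(2\Lambda+1)\tau)\leq C_2\tau^{-2m}F(s)^2$. The choice $\tau=(2C_2F(s))^{1/2m}$ halves $F$. Iterating, we see that $F$ vanishes beyond $s+CF(s)^{1/2m}$. The same then holds for the capacity of the superlevel sets, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prin2} and Corollary \ref{cor}]
In view of Proposition \ref{base}, it remains to prove \eqref{goal}. Fix $\ve>0$, and let $w_\beta$ be as in Lemma \ref{model}. By Proposition \ref{tv} and \eqref{mtx}, the densities $e^{-\vp_\beta}$ are bounded in $L^\lambda(\mu_\beta)$. So Lemma \ref{cap} and H\"older's inequality show that both $\MA_\beta(\vp_\beta)$ and $\MA_\beta(w_\beta)$ are at most $C_\ve\Capa_\beta^2$. By \eqref{tveq}, the set $\{|\vp_\beta-w_\beta|>3\ve\}$ has mass tending to zero for $\mu_\beta$, and hence for both of these measures.

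Lemma \ref{stab} with $(\vp,\vp')=(\vp_\beta,w_\beta)$ now gives $w_\beta-\vp_\beta\leq3\ve+o(1)$. Since $\sup\vp_\beta$ is bounded, it follows that $\vp_\beta$ is uniformly bounded. We can therefore apply the lemma again with the roles exchanged, and we get $\vp_\beta-w_\beta\leq3\ve+o(1)$. Thus $\limsup_{\beta\to0}\sup_X|\vp_\beta-W_\beta|\leq5\ve$, which proves \eqref{goal}.

On compact subsets of $X\backslash D$ we have $u_*(-\beta\ell)\to u_*(0)$ uniformly. As the potentials are uniformly bounded, \eqref{goal} gives the first statement of Corollary \ref{cor}. The second follows from \eqref{ma}, \eqref{goal} and \eqref{slice}, because $e^{-\psi}\nu=\MA(\psi)$ and $e^{-u_*(x)-x}=e^{-U_*(x)}$.
\end{proof}

\end{document}
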